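# Motivic integration along wild morphisms of formal schemes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Motivic integration, introduced by Kontsevich and developed by Denef and Loeser [DL], was extended by Sebag [S] to formal schemes over a complete discrete valuation ring $R$ with perfect residue field $k$. The Greenberg scheme $\mathrm{Gr}(X)$ of such a formal scheme carries a measure $\mu_X$ with values in a completed Grothendieck ring of varieties. The main theorem of [S] is the formula
$$\int_A\mathbf L^{-\alpha}\,d\mu_X=\int_B\mathbf L^{-\alpha\circ h-\operatorname{ord}\mathrm{Jac}_h}\,d\mu_Y .$$
Here $h:Y\to X$ is a morphism between formal schemes of the same dimension, $Y$ is generically smooth, and $h$ induces a bijection between the strongly measurable sets $B$ and $A$. The morphism must also be *tempered*: in particular, its Jacobian must be non-zero almost everywhere on $B$.

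Nicaise and Sebag [NS] corrected the value ring in mixed characteristic, and the book [CNS] weakens the assumptions of smoothness and measurability. The formula has since been extended to stacks [Y], [SU]; see also [dFM]. Versions for non-injective maps are known over valued fields of characteristic zero [CL], [BKL]. To our knowledge, none of these results gives information about an inseparable morphism. For a finite inseparable morphism the Jacobian vanishes identically, the image has measure zero, and the formula reduces to $0=0$.

In this article we prove a change of variables formula for arbitrary morphisms, with no assumption of temperedness or of equal dimensions. Let $p$ be the characteristic exponent of the fraction field of $R$. We first show that the image $S$ of a cylinder under any morphism has a dimension $\delta\in\mathbf Z[1/p]$, and that
$$\mathcal H^\delta(S)=\lim_{n=m!\to\infty}[\pi_nS]\,\mathbf L^{-\delta n}$$
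exists and is non-zero. This defines a motivic Hausdorff measure, which extends $\mu_X$ when $\delta=\dim X$. We then attach to $h$, at almost every arc, differentials of orders $1,p,p^2,\dots$ They have ranks $r_0,r_1,\dots$ and determine an integer $J_h$, which is $\operatorname{ord}\mathrm{Jac}_h$ in the tempered case. Put
$$\delta=\sum r_ip^{-i},\qquad f=\dim Y-\sum r_i .$$
These numbers take finitely many values; we fix one pair. If $h$ is injective on a set $B$ of non-zero measure, then $f=0$ and (Theorem 6.2.2)
$$\int_{h(B)}\mathbf L^{-\alpha}\,d\mathcal H^\delta=\int_B\mathbf L^{-\alpha\circ h-J_h}\,d\mu_Y .$$
Injectivity can be dropped as well. One obtains an analogue of Federer's coarea formula [F] (Theorem 6.2.1):
$$\int\Big(\int_{h^{-1}(x)}\varphi\,d\mathcal H^f\Big)d\mathcal H^\delta(x)=\int\varphi\,\mathbf L^{-J_h}\,d\mu_Y .$$

Two examples over $k[[t]]$, in characteristic $p$, show what is new. A prime denotes $d/dt$.

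1. The map $h(a,b,c)=(a^{p^2},\,c,\,a^pc+b^p)$ is a finite universal homeomorphism of affine $3$-space. Here $\delta=1+2/p$ and $J_h=\lfloor\operatorname{ord}(c')/p\rfloor$, and the image has measure $(\mathbf L^p-\mathbf L)/(\mathbf L^p-1)$. Thus $J_h$ depends on the derivatives of the arc.

2. The map $h(u,y_0,\dots,y_{p-1})=(u,\sum u^iy_i^p)$ goes from dimension $p+1$ to dimension $2$ and is nowhere smooth. It is nevertheless injective almost everywhere, with $\delta=2$. The formula compares the measures of [S] on both sides, with $J_h=\frac{p-1}2\operatorname{ord}(u')$.

Our formulas hold in the completed ring in which universally homeomorphic varieties are identified. For tempered morphisms in equal characteristic, [S] does not need this identification. For wild morphisms it is forced by the formula itself (Remark 6.3.3).

Three ideas are borrowed. Making a field extension separable by adjoining $\lambda$-functions goes back to Deveney and Mordeson, and Anscombe [A] used it to describe existentially definable sets locally. Our weights are, up to sign, fractional versions of the jet codimension of an arc [dFD], and our heavy arcs generalize Reguera's stable points [Re]. The integral is completed for a weighted supremum norm, as in non-archimedean measure theory [vR].

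Section 2 fixes notation. Section 3 studies weights, and Section 4 defines and computes $J_h$. Section 5 constructs the Hausdorff measure. Section 6 contains the two formulas and the examples.

## 2. Preliminaries

### 2.1. The notation

Let $t$ be a uniformizer of $R$ and $K$ its fraction field. Thus $p=1$ if $K$ has characteristic zero, and $R=k[[t]]$ if $p>1$. The letter $F$ always denotes a perfect extension of $k$. We write $R_F$ for the corresponding complete unramified extension of $R$, and $K_F$ for its fraction field.

Formal schemes are separated and topologically of finite type over $R$. The words "reduced" and "integral" refer to the structure sheaf, and $\dim X$ is the dimension of the generic fibre $X_K$. We put $\mathbb B^N=\operatorname{Spf}R\{x_1,\dots,x_N\}$.

We index the Greenberg schemes so that $\mathrm{Gr}_n(X)(F)=X(R_F/t^n)$, with $\mathrm{Gr}_0(X)=\operatorname{Spec}k$. This differs by one from [S]. Points of $\mathrm{Gr}(X)$ are called *arcs*, and $\pi_n$ is the truncation. For a point $z$ of one of these schemes, $\kappa(z)$ is the *perfect closure* of its residue field, and $\dim z$ is the transcendence degree of $\kappa(z)$ over $k$.

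For a set $B$ of arcs, $B(F)$ is the set of $F$-points with image in $B$. A morphism is *injective on $B$* if it is injective on every $B(F)$. For $h:Y\to X$ and $x\in\mathrm{Gr}(X)$, put $Y_x=Y\times_X\operatorname{Spf}R_{\kappa(x)}$. Its arcs are the arcs of $Y$ above $x$.

For $y\in Y(R_F)$, the ball $\mathcal B(y,m)$ is the set of arcs of $Y\hat\otimes R_F$ congruent to $y$ modulo $t^m$. An *isometry* is a map which preserves and reflects congruences modulo powers of $t$, over all extensions of $F$.

Topological terms applied to Greenberg schemes refer to the *constructible* topology. Thus $\mathrm{Gr}(X)$ is compact, and the cylinders form a basis of open and closed sets. If $U\subset X_K$ is Zariski open, $\mathrm{Gr}(U)$ is the open set of arcs whose generic point lies in $U$. For the smooth locus we write $\mathrm{Gr}(X)^{\rm sm}$ and speak of *smooth arcs*.

**2.1.1. Definition.** An *image set* is a set $S=h(C)\subset\mathrm{Gr}(X)$, where $h:Y\to X$ is any morphism and $C\subset\mathrm{Gr}(Y)$ is a cylinder.

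Image sets are compact. They are preserved by finite unions and by intersection with cylinders. Each $\pi_nS$ is constructible, because $\pi_nC$ is constructible by the Greenberg–Schappacher theorem (see [S]).

### 2.2. The Grothendieck rings

Let $Z$ be a constructible subset of a $k$-variety. We write $\mathcal M_Z$ for the Grothendieck ring of $Z$-varieties, modulo universal homeomorphisms and with $\mathbf L$ inverted [NS]. A morphism which is bijective on geometric points preserves classes. We identify constructible sets along such morphisms.

The *degree* of $a\in\mathcal M_F$ is the infimum of the integers $c$ such that $a$ is a combination of terms $[V]\mathbf L^{-i}$ with $\dim V-i\le c$. The separated completion is $\widehat{\mathcal M}_F$. The Poincaré polynomial [NS, §4] shows that $\deg[V]=\dim V$. In particular, a non-empty constructible set has non-zero class. Extending $F$ does not increase degrees, and the filtered ring $\mathcal M_F$ commutes with increasing unions of fields.

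An element $a\in\mathcal M_Z$ has values $a(z)\in\mathcal M_{\kappa(z)}$ and a total class $|a|\in\mathcal M_k$.

**2.2.1. Lemma.** *The sets $\{\deg a(z)\le c\}$ and $\{\dim z\le c\}$ are open in the constructible topology of $Z$. If $\deg a(z)+\dim z\le c$ for all $z$, then $\deg|a|\le c$. If $a(z)=0$ for all $z$, then $a=0$.*

*Proof.* A relation in $\mathcal M_{\kappa(z)}$ involves finitely many varieties and morphisms. They spread out, with fibres of constant dimension, over a finite radicial cover of a dense open subset of the Zariski closure of $z$. Such a cover does not change the ring. Conclude by noetherian induction. ∎

### 2.3. The dimension of fibres

We use two known facts.

**(O)** If $Y$ is flat and $Y_K$ has pure dimension $n$, then the special fibre has pure dimension $n$ (Oesterlé; see [S, §2]). Each of its closed points is the specialization of a point of $Y_K$.

**(K)** For a morphism of analytic spaces, the locus where the local dimension of the fibre is at least a given integer is Zariski closed (Kiehl; see [D, Théorème 4.9]). It commutes with extension of the ground field.

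## 3. Weights of arcs

### 3.1. The definition

**3.1.1. Definition.** Let $\delta\ge0$ be rational. The *$\delta$-weight* of an arc $x$ is
$$w_\delta(x)=\limsup_{n=m!\to\infty}\,(\dim\pi_nx-\delta n).$$
The arc is *$\delta$-heavy* if $w_\delta(x)>-\infty$. A set $S$ of arcs is *$\delta$-bounded* if there is an integer $q\geq 1$ with $q\delta\in\mathbf N$ such that
$$\dim\pi_{n+q}x-\dim\pi_nx\le q\delta\qquad(x\in S,\ n\in q\mathbf N).$$

On a $\delta$-bounded set, the integers $\dim\pi_nx-\delta n$, for $n\in q\mathbf N$, decrease to $w_\delta(x)\le0$. Such a set has no $\delta'$-heavy arc for $\delta'>\delta$. If it is compact, then so is
$$S_{\ge c}=\{x\in S: w_\delta(x)\ge c\}.$$

**3.1.2. Lemma.** *Let $h:Y\to X$ be a morphism with $\dim Y\le n$. Suppose that the fibres of $h_K$ have local dimension at least $n-s$ on a dense Zariski open subset of $Y_K$. Then $h(\mathrm{Gr}(Y))$ is $s$-bounded.*

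*Proof.* By (K), the hypothesis holds everywhere and after extension of scalars. We may assume that $Y$ is affine and $X=\mathbb B^N$. Let $x=h(y)$, let $F=\kappa(\pi_mx)$, and lift $\pi_mx$ to $a\in R_F^N$.

Let $Y'$ be the flat formal $R_F$-scheme obtained from $Y\hat\otimes R_F$ by adjoining $\xi=(h-a)/t^m$. Its generic fibre is a Weierstrass domain of $Y_{K_F}$. So $Y'$ has dimension at most $n$, and the rigid fibres of $\xi$ have local dimension at least $n-s$.

Lift a closed point of the special fibre $Y'_0$ to a rigid point. Apply (O) to the closure of a component of dimension at least $n-s$ of the fibre of $\xi$ through that point. This shows that the fibres of $\bar\xi:Y'_0\to\mathbf A^N_F$ have dimension at least $n-s$ at every closed point. Hence the image of $\bar\xi$ has dimension at most $s$. Finally, $y$ lifts to $Y'$, and $\kappa(\pi_{m+1}x)$ is the perfect closure of $F(\bar\xi(y))$. ∎

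In particular, $\mathrm{Gr}(Y)$ is $n$-bounded for $n=\dim Y$. We call its $n$-heavy arcs simply the *heavy arcs of $Y$*. They lie in $\mathrm{Gr}(U)$ for every dense Zariski open $U\subset Y_K$.

### 3.2. The stable sets

**3.2.1. Definition.** An image set $S$ is *$\delta$-stable of level $q$* if $q\delta\in\mathbf N$ and, for every positive multiple $n$ of $q$, all fibres of $\pi_{n+q}S\to\pi_nS$ have class $\mathbf L^{q\delta}$.

Every multiple of a level is again a level. Stability is preserved by intersection with a cylinder, and it can be checked on a finite partition into cylinders.

**3.2.2. Lemma.**

1. *On a non-empty $\delta$-stable set, $w_\delta$ is bounded above and is finite somewhere.*
2. *If $S\subset S'$ are $\delta$-stable of level $q$, then $S=S'\cap\pi_q^{-1}(\pi_qS)$.*

*Proof.* 1. The fibres have dimension $q\delta$, so $w_\delta\le\dim\pi_qS-q\delta$. Choosing successively points of maximal dimension in the fibres gives a heavy arc. It lies in $S$ by compactness.

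2. Each fibre for $S$ is contained in the corresponding fibre for $S'$ and has the same class. They are therefore equal. Conclude by compactness. ∎

### 3.3. The subimmersions

Let $h:Y\to X$ be a morphism and $y\in\mathrm{Gr}(Y)^{\rm sm}(F)$. Let $T$ and $V$ be the tangent spaces of $Y_{K_F}$ at $y$ and of $X_{K_F}$ at $h(y)$. They contain canonical lattices, consisting of the vectors with integral coordinates in any local embedding into some $\mathbb B^N$. For a subgroup $E$ of $T$, $V$ or $T\times V$, let $E^0$ be its intersection with the lattice. Put
$$j_h(y)=\operatorname{lg}\big((dh\,T)^0/dh(T^0)\big).$$
Here $\operatorname{lg}$ is the length over $R_F$. When $p>1$ it is the dimension over $F$, and we use it in that sense for all $F$-vector spaces.

**3.3.1. Definition.** Let $U\subset Y_K$ be Zariski open and smooth of pure dimension $n$. We say that $h$ is a *subimmersion of rank $s$ on $U$* if, for every complete extension $L$ of $K$, the non-empty fibres of $U_L\to X_L$ over $L$-points are smooth of pure dimension $f=n-s$.

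We keep this hypothesis for the rest of the section.

**3.3.2. Lemma.** *Suppose $X=\mathbb B^N$. Every $y_0\in\mathrm{Gr}(U)$ lies in a cylinder $C\subset\mathrm{Gr}(U)$ on which $j_h$ has a constant value $j$, and for which the following holds. There is a projection $v$ onto $s$ of the coordinates such that, for all large $m$:*

1. *every $F$-point of $\pi_mC$ lifts to $C(F)$;*
2. *for every $y\in C(F)$, there are a bijective isometry $\theta:t^mR_F^n\to\mathcal B(y,m)$, given by power series, and an $s\times n$ matrix $M$ over $R_F$ with cokernel of length $j$, such that $vh\theta(u)=vh(y)+Mu$;*
3. *for every such $y$, the map $v$ is an isometry on $h(\mathcal B(y,m))$.*

*Proof.* Embed a neighbourhood of $y_0$ in $\mathbb B^{N'}$, with ideal $I$. By smoothness there are $P_1,\dots,P_{N'-n}\in I$, whose Jacobian matrix has maximal rank at $y_0$, and a function $a$ with $aI\subset(P)$ and $a(y_0)\ne0$. Let $\Delta$ be a maximal minor of least order at $y_0$. Let $z$ be the $n$ coordinates which do not index its columns.

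Choose $C$ so that the orders of $a$ and $\Delta$ are constant on $C$ and $\Delta$ remains of least order. Let $m_1$ exceed these orders and the level of $C$. For $y\in C(F)$, multiply $P(y+t^{m_1}\xi)$ by the adjugate of the chosen square submatrix, and divide by $t^{m_1}\Delta(y)$. By Cramer's rule and Hensel's lemma, the resulting equations express $\xi$ as a restricted power series over $R_F$ in $z(\xi)$. So $z$ is an isometry from $\mathcal B(y,m_1)$ onto a ball.

This proves 1: a lift with prescribed $z$-coordinates exists over an extension of $F$ and is unique, so it is defined over $F$.

Let $M_0$ be the matrix of $dh$ in the coordinates $z$. It has rank $s$, and $j_h$ is the least order of its $s\times s$ minors. Its entries are functions on $Y$ divided by $\Delta$. After shrinking $C$, this order is therefore a constant $j$, attained by a fixed minor. Let $v$ consist of the coordinates indexing the rows of this minor, and put $M=vM_0$. By Cramer's rule, $M_0=EM$ and $MM'=t^j$ for integral matrices $E$ and $M'$.

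Take $m>m_1+j$, larger than the level of $C$, and put $z=z(y)+t^mu'$. Then
$$h=h(y)+t^m\big(M_0u'+t^{m-m_1}H(u')\big),$$
where $H$ is restricted over $R_F$. The substitution $u''=u'+t^{m-m_1-j}M'vH(u')$ is the identity modulo $t$, hence an automorphism of the polydisc. It gives $vh=vh(y)+t^mMu''$, which is 2. It also gives
$$h=h(y)+t^m\big(EMu''+t^{m-m_1}H'(u'')\big)$$
with $H'$ restricted.

The fibres of $h$ are smooth of dimension $f$ and lie in cosets of $\ker M$. By analytic continuation, $H'$ is constant on these cosets. If $Mu_1\equiv Mu_2 \bmod t^c$ with $c\ge j$, then $u_1-u_2\in\ker M+t^{c-j}R_F^n$. Hence $t^jH'(u_1)\equiv t^jH'(u_2)\bmod t^c$. This congruence is trivial for $c<j$. Since $m-m_1>j$, assertion 3 follows. ∎

The conclusions persist when $C$ is shrunk. They show that every cylinder contained in $\mathrm{Gr}(U)$ is $n$-stable. Taking $h$ constant, we see that *the heavy arcs are dense among the smooth arcs* of an equidimensional formal scheme.

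Moreover, for $l\ge m+j$,
$$\pi_l\,h(\mathcal B(y,m))\simeq Mt^mR_F^n/t^lR_F^s\simeq\mathbf A_F^{\,s(l-m)-j},\tag{1}$$
and the fibres of $\pi_l\mathcal B(y,m)$ over this set have dimension $f(l-m)+j$.

For $x=h(y)$, let $w_f(y/x)$ be the weight of $y$ as an arc of $Y_x$, over the field $\kappa(x)$.

**3.3.3. Lemma.** *For $y\in\mathrm{Gr}(U)$ and $x=h(y)$,*
$$w_n(y)-j_h(y)=w_s(x)+w_f(y/x).$$
*The three weights are at most $0$, and $w_f(y/x)=0$ if $f=0$.*

*Proof.* Apply Lemma 3.1.2 to the closure of $U$ and to the closure of its fibre. This gives the last sentence, and shows that the three weights are decreasing limits.

Let $\tau_m$ be the transcendence degree of $\pi_my$ over $\kappa(x)$. For $l\gg m\gg0$, the pair $(\pi_my,\pi_lx)$ has dimension $\dim\pi_lx+\tau_m$. Applying (1) over $\kappa(\pi_my)$ gives
$$\dim\pi_ly-f(l-m)-j\ \le\ \dim\pi_lx+\tau_m\ \le\ \dim\pi_my+s(l-m)-j.$$
Subtract $sl+fm$, and let $l$ and then $m$ tend to infinity. ∎

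## 4. The Jacobian of a morphism

### 4.1. The definition

Let $h:Y\to X$ be arbitrary, let $y$ be a smooth arc, and put $F=\kappa(y)$ and $L=K_F$.

**4.1.1. Definition.** The *differential of order $p^i$* of $h$ at $y$ is the set $\Gamma_i\subset T\times V$ of pairs $(\dot\gamma(0),b)$, where $\gamma:\operatorname{Spf}L[[\sigma]]\to Y_L$ is a formal curve through $y$ such that
$$h(\gamma(\sigma))=h(y)+b\,\sigma^{p^i}+O(\sigma^{p^i+1}).$$
Let $T_i\subset T$ and $W_i\subset V$ be its two projections. We put
$$r_i=\dim T_i-\dim T_{i+1},$$
$$J_h(y)=\sum_{i\ge0}\Big(\operatorname{lg}\big(W_i^0/\mathrm{pr}_2\Gamma_i^0\big)-\operatorname{lg}\big(T_i^0/\mathrm{pr}_1\Gamma_i^0\big)\Big).$$
If $p=1$, only the index $i=0$ is used, and $T_1=\ker dh$.

The set $\Gamma_i$ does not depend on the coordinates chosen on $X$. The set $\Gamma_0$ is the graph of $dh$, so the first term of $J_h$ is $j_h$. We shall see that at every heavy arc the $\Gamma_i$ are groups, the $T_i$ are vector spaces, and the sum is finite.

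### 4.2. The towers

In this subsection $p>1$. Define
$$g:\mathbb B^p\to\mathbb B^1,\qquad g(\eta)=\sum_{a<p}t^a\eta_a^p .$$
Applying $g$ coordinatewise and iterating gives $g^i:\mathbb B^{Np^i}\to\mathbb B^N$. This map is bijective on points with values in any ring with $p$-basis $t$, such as $R_F$ or $K_F$. We denote its inverse by $\lambda^i$.

The map $g^i$ identifies $\mathrm{Gr}_n(\mathbb B^{Np^i})$ with $\mathrm{Gr}_{np^i}(\mathbb B^N)$. So it takes $s$-bounded sets to $sp^{-i}$-bounded sets, preserving weights, and it takes $s$-stable sets to $sp^{-i}$-stable sets.

All rings below are finite over their subrings of $p$-th powers. We use the following standard facts.

- A $p$-basis of the fraction field of a domain is a $p$-basis of its localization at some non-zero element.
- The family $(t,c)$ is a $p$-basis of a reduced $K$-algebra $O$ if and only if the relative Frobenius of the map from the polynomial ring $K[c]$ to $O$ is bijective. The latter condition is stable under base change. It implies that $O$ is reduced and formally étale over $K[c]$.
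- This condition passes to $t$-adic completions. On a principal open subset of an affinoid, it means that $c$ is a system of étale coordinates.

**4.2.1. Definition.** Let $\operatorname{Spf}A_0$ be flat and integral, and let $\xi_0\in A_0^N$. A *tower* is an increasing sequence of domains $A_i=A_0[\xi_i]$, with $\xi_i\in A_i^{Np^i}$ and $g(\xi_{i+1})=\xi_i$, such that $t$ is not a $p$-th power in $E_i=\operatorname{Frac}A_i$. We put
$$Y_i=\operatorname{Spf}\hat A_i\subset Y_0\times_{\mathbb B^N}\mathbb B^{Np^i},$$
and let $h_i:Y_i\to\mathbb B^{Np^i}$ be given by $\xi_i$.

A $p$-basis $(t,v,z)$ of $A_i[1/t\Delta]$ is *adapted* if $v\subset\xi_i$, $z\subset A_0$ and $\partial\xi_i/\partial z=0$.

Adapted $p$-bases exist for some $\Delta\neq0$: take $v\subset\xi_i$ maximal with $dt,dv$ independent, and complete it by elements of $A_0$. Since completion is flat, $\{\Delta\ne0\}$ is dense in $(Y_i)_K$.

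**4.2.2. Lemma.** *In any tower, the dimension of $\Omega_i=\Omega_{E_i/K(\xi_i)}$ is constant for $i\ge e$, for some $e$. For any such $e$, and any adapted $p$-basis $(t,v,z)$ of $A_e[1/t\Delta]$, the morphism $h_e$ is a subimmersion of rank $|v|$ on $\{\Delta\ne0\}$.*

*Proof.* The space $\Omega_i$ is generated by $dA_0$. So $\Omega_i\otimes E_{i+1}\to\Omega_{i+1}$ is surjective, which proves the first assertion. Then $dz$ is a basis of every $\Omega_{e+m}$, and $E_{e+m}$ has an adapted $p$-basis $(t,v',z)$.

By formal étaleness there is a unique $K$-homomorphism $\Theta:E_e\to E_e[[\tau]]$ which lifts the identity, fixes $v$, and sends $z$ to $z+\tau$. Let $\Theta'$ be its analogue for $E_{e+m}$ and $v'$.

The entries of $\xi_e=g^m(\xi_{e+m})$ are $K$-linear combinations of $p^m$-th powers. So $\Theta'$ fixes them modulo $(\tau)^{p^m}$. In particular it fixes $v$ modulo this ideal. By uniqueness, $\Theta'\equiv\Theta \bmod (\tau)^{p^m}$ on $E_e$.

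Since $m$ is arbitrary, $\Theta\xi_e=\xi_e$. Thus all Taylor coefficients of $h_e$ of positive order in the variables $z$ vanish identically. The fibres of $h_e$ therefore coincide locally with those of the smooth map $v$. ∎

### 4.3. The reduction to a subimmersion

**4.3.1. Proposition.** *Let $Y=\operatorname{Spf}A_0$ be flat and integral of dimension $d$, and suppose that $Y_K$ has a smooth point. Let $h:Y\to\mathbb B^N$ be a morphism.*

1. *On the heavy arcs, the $r_i$ are defined and constant, and almost all are zero. The function $J_h$ is defined and locally constant there.*
2. *Put $\delta=\sum r_ip^{-i}$ and $f=d-\sum r_i$. There is a tower over $(Y,h)$ such that, for large $e$, the morphism $h_e$ is a subimmersion of rank $p^e\delta$ on a dense Zariski open set of dimension $n_e=p^e\delta+f$.*
3. *The injection $\mathrm{Gr}(Y_e)\to\mathrm{Gr}(Y)$ identifies the heavy arcs of $Y_e$ with those of $Y$, and its image contains all smooth arcs. On heavy arcs,*
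$$w_d-J_h=w_{n_e}-j_{h_e}.$$

If $p=1$, we take $Y_e=Y$ and $g=\mathrm{id}$. The proposition then follows from the constant rank theorem. So assume $p>1$.

*Proof. The construction.* Suppose that $A_i$ has been constructed. Choose an adapted $p$-basis $(t,v_i,z_i)$ of $O_i=A_i[1/t\Delta_i]$, with $\Delta_i$ a multiple of $\Delta_{i-1}$. Put $s_i=|v_i|$, $f_i=|z_i|$ and $n_i=s_i+f_i$. Let
$$O_i'=O_i[\eta]/(g(\eta)-v_i),$$
where $\eta$ consists of $ps_i$ variables.

By base change, $O'_i$ is reduced and has $p$-basis $(t,\eta,z_i)$. It is obtained from a polynomial ring over $O_i$ by adjoining $p$-th roots. Hence it is a domain containing $O_i$.

Since $\partial\xi_i/\partial z_i=0$, the entries of $\xi_i$ lie in $O_i^p[t,v_i]\subset (O_i')^p[t]$. So $\xi_i=g(\xi_{i+1})$ for a unique tuple $\xi_{i+1}$ in $O_i'$, and this tuple contains $\eta$. Put $A_{i+1}=A_0[\xi_{i+1}]$. Then $O_i'=A_{i+1}[1/t\Delta_i]$.

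Let $U_i\subset(Y_i)_K$ and $U_i'\subset(Y_{i+1})_K$ be defined by $\Delta_i\ne0$. We have a commutative square
$$\begin{array}{ccc}U_i'&\xrightarrow{\ c_i'=(\eta,z_i)\ }&\mathbb B_K^{n_{i+1}}\\ \downarrow&&\quad\downarrow{\scriptstyle g\times\mathrm{id}}\\ U_i&\xrightarrow{\ c_i=(v_i,z_i)\ }&\mathbb B_K^{n_i}\end{array}\tag{2}$$
with étale horizontal maps. Both vertical maps are bijective on $F$-valued arcs. Indeed, an arc of $U_i$ extends uniquely to $O_i'$ by $\eta=\lambda(v_i)$, and $\xi_{i+1}=\lambda(\xi_i)$ is then integral.

Choose $e$ as in Lemma 4.2.2. Then $f_i=f_e$ for $i\geq e$, and $h_e$ is a subimmersion of rank $s_e$ on $U_e$.

*The weights.* For an arc $(v,z)$ of $\mathbb B^{s_i+f_i}$, the number $\dim(\pi_av,\pi_bz)-s_ia-f_ib$ is non-increasing in $a$ and in $b$. Comparing $(a,b)=(l,l)$, $(pl,l)$ and $(pl,pl)$ shows that $g\times\mathrm{id}$ preserves weights. Lemma 3.3.3, applied to $c_i$ and $c'_i$, now gives
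$$w_{n_{i+1}}-j_{c_i'}=w_{n_i}-j_{c_i}\quad\text{on }\mathrm{Gr}(U_i).\tag{3}$$
So heavy arcs correspond at all stages. The image of $\mathrm{Gr}(Y_e)$ is compact and contains the heavy arcs of $Y$. By density it contains all smooth arcs.

*The tangent spaces.* Let $y$ be heavy, so that it lifts to every $U_i$. We claim that $(u,b)\mapsto(u,\lambda^ib)$ identifies $\Gamma_i$ with the tangent space of $U_i$ at $y$, viewed inside $T\times L^{Np^i}$.

A tangent vector $(u,\lambda^ib)$ is tangent to a formal curve in $U_i$. Along this curve, $h=g^i(\xi_i)=h(y)+b\sigma^{p^i}+O(\sigma^{2p^i})$. Hence $(u,b)\in\Gamma_i$.

Conversely, let $\gamma$ and $b$ be as in Definition 4.1.1. The local ring $\Lambda=\bigcup_mL[[\sigma^{1/p^m}]]$ has $p$-basis $t$. So $\gamma$ extends step by step to a homomorphism $A_i\to\Lambda$. It sends $\xi_i$ to
$$\lambda^i(h\gamma)=\lambda^i(h(y))+\lambda^i(b)\,\sigma+(\text{terms of exponent}>1).$$
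Thus $A_i=A_0[\xi_i]$ maps into the subring of series having no exponent strictly between $0$ and $1$. On that subring, discarding the terms of exponent greater than $1$ is a homomorphism to $L[\sigma]/\sigma^2$. This yields the tangent vector $(\dot\gamma(0),\lambda^ib)$ and proves the claim. The identification respects lattices and lengths.

It follows that $\lambda^iW_i$ is the image of $dh_i$, of dimension $s_i$. Since $dg=0$, the square (2) shows that the differential of $U_i'\to U_i$ kills $\partial/\partial\eta$. Its image is the span of $\partial/\partial z_i$, which is $\ker dh_i$ and injects into $T$. Hence $T_{i+1}=\ker dh_i$ has dimension $f_i$, and the kernel of $\Gamma_{i+1}\to T$ has dimension $ps_i$.

The substitution $\sigma\mapsto\sigma^p$ shows that this kernel contains $0\times W_i$. As $\lambda^{i+1}W_i$ is a subspace of dimension $ps_i$, they are equal. We obtain exact sequences
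$$0\to T_{i+1}\to\Gamma_i\to W_i\to0,\qquad 0\to W_i\to\Gamma_{i+1}\to T_{i+1}\to0.\tag{4}$$
We also obtain $r_0=s_0$ and $r_{i+1}=f_i-f_{i+1}=s_{i+1}-ps_i$. Therefore $f=f_e$ and $p^e\delta=s_e$.

*The Jacobian.* Write the $i$-th term of $J_h$ as $j_i-j_i'$. Then $j_i=j_{h_i}(y)$ and $j_0'=0$. For $i\ge e$ we have $T_{i+2}=T_{i+1}$. So (4) gives $\Gamma_{i+1}=T_{i+1}\times W_i$, and $j_{i+1}=j_{i+1}'=0$.

Let $a$ be the colength of $v_i(\lambda^iW_i^0)$ in $R_F^{s_i}$, and $b$ the colength of $dz_i(T_{i+1}^0)$ in $R_F^{f_i}$. The maps $dc_i$ and $dc_i'$ are block triangular with respect to the two sequences (4). Hence
$$j_{c_i}=(a+j_i)+b,\qquad j_{c_i'}=a+(b+j'_{i+1}).$$
Summing over $i$, we get
$$J_h=j_{h_e}+\sum_{i<e}(j_{c_i}-j_{c_i'}).\tag{5}$$
This function is locally constant by Lemma 3.3.2. The equality of weights follows from (3) and (5). ∎

Suppose now that $Y$ is flat, integral and affine, but that $Y_K$ has no smooth point. Then $t=(a/b)^p$ in its function field, so all arcs lie in $\{b=0\}$. By noetherian induction, every affine formal scheme therefore has finitely many flat integral closed formal subschemes such that each arc is a smooth arc of one of them.

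## 5. The motivic Hausdorff measure

### 5.1. The structure of image sets

An image set can be Zariski dense in a space of larger dimension, so the measure cannot be defined through Zariski closures. The next theorem takes their place.

**5.1.1. Theorem.** *Let $S$ be a non-empty image set. There is a unique $\delta\in\mathbf Z[1/p]$ such that $S$ is $\delta$-bounded and contains a $\delta$-heavy arc. Every $\delta$-heavy arc of $S$ lies in a cylinder $D$ such that $S\cap D$ is $\delta$-stable.*

We call $\delta$ the *dimension* of $S$. By Lemma 3.2.2, a non-empty $\delta$-stable set has dimension $\delta$.

*Proof.* Uniqueness is clear. We may assume that $S=h(C)$, with $Y$ affine and $X=\mathbb B^N$.

*First step: the dimension.* Choose subschemes $Z_\nu\subset Y$ as at the end of §4.3, and keep those which have a smooth arc in $C$. Let $\delta_\nu$ be the number attached to $h|_{Z_\nu}$ by Proposition 4.3.1, and put $\delta=\max\delta_\nu$. The cylinder $C$ contains a heavy arc of $Z_\nu$. Its image is $\delta_\nu$-heavy, by Proposition 4.3.1 and Lemma 3.3.3.

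Take $e$ large and put $s=p^e\delta$. Let $Y'$ be finite over $\coprod(Z_\nu)_e$, with generic fibre the normalization. Let $h':Y'\to\mathbb B^{Np^e}$ be the induced map. On a component of $Y'_K$ of dimension $n$, the fibres of $h'$ have local dimension at least $n-s$ everywhere, by (K).

The heavy arcs of $Z_\nu$ lift to $Y'$. By compactness and density, so do all its smooth arcs. Hence $S\subset g^eh'(\mathrm{Gr}(Y'))$, and $S$ is $\delta$-bounded by Lemma 3.1.2.

*Second step: a sheet through a heavy arc.* Let $x=h(y)$ be $\delta$-heavy, with $y\in C$. Let $A_0\subset R_{\kappa(y)}$ be the image of $\mathcal O(Y)$. The rings $A_0[\lambda^ih(y)]\subset R_{\kappa(y)}$ form a tower.

After increasing $e$, Lemma 4.2.2 gives a formal scheme $Y''\to Y$ and a lift $h'':Y''\to\mathbb B^{Np^e}$ of $h$. It is a subimmersion on a Zariski open set $U''$ to which $y$ lifts. If $p=1$, take for $Y''$ the Zariski closure of $y$.

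Replace $S$ and $x$ by their preimages under $g^e$. The preimage of $S$ is again an image set, and it suffices to prove that it is $s$-stable near $x$.

Apply Lemma 3.3.2 to $h''$ at $y$. We obtain $C''$, $v$ and $j$, and we may assume $h''(C'')\subset S$. The rank of $h''$ is at least $s$, by Lemma 3.1.2, since $x$ is heavy. It is at most $s$, by Lemma 3.3.3 applied to a heavy arc of $C''$. Shrink $U''$ to the locus where $vh''$ is smooth, say of relative dimension $f$. This locus contains the arcs of $C''$.

*Third step: there is no other sheet.* Consider
$$P=Y'_K\times_{\mathbb B_K^{Np^e}}U''\ \subset\ Q=Y'_K\times_{\mathbb B_K^s}U'',$$
where the second product is formed using $v$. The space $Q$ is smooth over $Y'_K$, hence normal. Let $Q^*$ be the union of its connected components not contained in $P$, and put $P^*=P\cap Q^*$.

Above a component of $Y'_K$ of dimension $n$, we have $\dim P^*\le n+f-1$. Since $P^*$ is open in $P$, the fibres of $P^*\to\mathbb B_K^{Np^e}$ have local dimension at least $(n-s)+f$. Apply Lemma 3.1.2 to the closure of each irreducible component of $P^*$. It shows that the images of the arcs of $P^*$ form an $(s-1)$-bounded set, which is empty if $s=0$. So $x$ is not such an image.

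For a cylinder $D\ni x$ and an integer $m$, consider the arcs $(y',y'')$ of $Q^*$ satisfying
$$y''\in C'',\qquad h''(y'')\in D,\qquad h'(y')\equiv h''(y'')\bmod t^m.\tag{6}$$
They form a compact set. By the previous paragraph, the intersection of these sets over all $D$ and $m$ is empty. So one of them is empty. For this $D$ and $m$:

$(*)$ *The conditions (6), together with $vh'(y')=vh''(y'')$, imply $h'(y')=h''(y'')$.*

*Fourth step: stability.* Increase $m$ so that it exceeds the levels of $D$ and $C''$ and Lemma 3.3.2 applies. Put $l=m+j$ and
$$D'=D\cap\pi_l^{-1}(\pi_lh''(C'')).$$
This is a cylinder containing $x$. Over a large algebraically closed field $F$, every ball of radius $|t|^l$ in $D'$ has the form $\mathcal B=\mathcal B(h''(y_1),l)$ with $y_1\in C''(F)$.

By Lemma 3.3.2, $v$ maps $\mathcal B\cap h''(\mathcal B(y_1,m))$ isometrically onto the ball $v(\mathcal B)$. Any point of $S\cap\mathcal B$ is of the form $h'(y')$, after extending $F$. By $(*)$, it equals the point of $\mathcal B\cap h''(\mathcal B(y_1,m))$ with the same image under $v$.

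So $v$ is a bijective isometry from $S\cap\mathcal B$ onto $v(\mathcal B)$. For $n\ge l$, it therefore maps each fibre of $\pi_{n+1}(S\cap D')\to\pi_n(S\cap D')$ onto the corresponding fibre for $\mathbb B^s$, bijectively on geometric points. As $v$ is defined over $k$, these fibres have class $\mathbf L^s$. ∎

### 5.2. The definition of the integral

Fix $\delta$. A *function* $\varphi$ on $\mathrm{Gr}(X)$ is a family of elements $\varphi(x)\in\widehat{\mathcal M}_{\kappa(x)}$. Functions on subsets are extended by zero. Put
$$\deg_\delta\varphi=\sup_{\varphi(x)\ne0}\big(\deg\varphi(x)+w_\delta(x)\big).$$
We say that $\varphi_\nu$ tends to $\varphi$ if $\deg_\delta(\varphi-\varphi_\nu)\to-\infty$. Only the values at $\delta$-heavy arcs matter, so a function need only be defined there.

Let $S$ be $\delta$-stable of level $n$, and let $a\in\mathcal M_{\pi_nS}$. The function $x\mapsto a(\pi_nx)$ on $S$ is called *elementary*. We assign to it the integral $|a|\,\mathbf L^{-\delta n}\in\widehat{\mathcal M}_k$. This does not change when $n$ is replaced by a multiple.

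**5.2.1. Proposition.** *If $\varphi=\sum\varphi_i$ is a finite sum of elementary functions, then*
$$\deg\Big(\sum\int\varphi_i\Big)\le\deg_\delta\varphi.$$

*Proof.* Suppose first that there is a single term, and that $\deg_\delta\varphi\le c$. For $x\in S$, the sequence
$$\deg a(\pi_lx)+\dim\pi_lx-\delta l,\qquad l=n,2n,\dots,$$
decreases to $\deg\varphi(x)+w_\delta(x)$. So it is at most $c$ for some $l$. This is an open condition on $x$, and by compactness one $l$ works for all $x$. Lemma 2.2.1 gives the inequality.

In general, let $S$ be any image set of dimension $\delta$ containing the stable sets $S_i$ of the $\varphi_i$. By Theorem 5.1.1 and compactness, there is a cylinder $D_c\supset S_{\ge c}$ such that $S\cap D_c$ is stable.

By Lemma 3.2.2, each $S_i\cap D_c$ is cut out of $S\cap D_c$ by a cylinder. So $\varphi1_{D_c}$ is elementary, with integral $\sum\int\varphi_i1_{D_c}$, and the first case applies to it. As $c\to-\infty$, the elementary functions $\varphi_i-\varphi_i1_{D_c}$ tend to $0$. By the first case, so do their integrals. ∎

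**5.2.2. Definition.** A function is *$\mathcal H^\delta$-integrable* if it is a limit of finite sums of elementary functions. Its integral $\int\varphi\,d\mathcal H^\delta$ is the limit of their integrals. A set is *measurable* if its characteristic function is integrable.

By Proposition 5.2.1, the integral is well defined and linear, and its degree is at most $\deg_\delta\varphi$. The proof shows that every integrable function is a limit of elementary functions. These notions are unchanged by open and closed immersions.

For $\delta=0$, a function supported on finitely many arcs with $\kappa(x)$ finite over $k$ is integrable. Its integral is the sum of its values, regarded as classes over $k$.

**5.2.3. Proposition.**

1. *If $A$ is measurable, then for every $c$ there is a stable set $S$ with $w_\delta<c$ on $A\triangle S$. Moreover $\deg\mathcal H^\delta(A)=\sup_Aw_\delta$.*
2. *An image set $S$ of dimension at most $\delta$ is measurable, and*
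$$\mathcal H^\delta(S)=\lim_{n=m!\to\infty}[\pi_nS]\,\mathbf L^{-\delta n}.$$
*This is non-zero exactly when $S$ has dimension $\delta$.*

*Proof.* 1. Choose $\varphi$ elementary on a stable set $S'$, with $\deg_\delta(1_A-\varphi)<c$. The subsets $\{\deg(\varphi-1)<0\}$ and $\{\deg\varphi<0\}$ of $S'$ are open and disjoint. They cut the compact set $S'_{\ge c}$ into its parts inside and outside $A$. So some cylinder $D$ meets $S'_{\ge c}$ exactly in $A\cap S'_{\ge c}$, and we take $S=S'\cap D$.

For a stable set of level $n$, the degree formula follows from Proposition 5.2.1 and the inequality $w_\delta\le\dim\pi_nS-\delta n$. It extends to $A$ by approximation.

2. Take $D_c$ as in the proof of Proposition 5.2.1. By compactness, $\dim\pi_n(S\setminus D_c)-\delta n<c$ for every large factorial $n$. Let $c\to-\infty$. The last assertion follows from 1. ∎

Let $X$ be flat of pure dimension $d$. By 2, the measure $\mathcal H^d$ agrees on cylinders with the measure of [S]. By 1, the cylindrical approximations of [S] converge in our sense. Thus the measurable sets of [S], and the functions $\mathbf L^{-\alpha}$ with $\alpha$ exponentially integrable, are measurable and integrable here, with the same integrals. We write $\mu_X=\mathcal H^d$.

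**5.2.4. Remark.** Take $S=\mathrm{Gr}(X)$ in the proof of Proposition 5.2.1, and suppose given a family of cylinders covering the heavy arcs of $X$. Since $S_{\geq c}$ is compact, every $\mu_X$-integrable function is a limit of finite sums of elementary functions, each supported on a cylinder inside a member of the family. Likewise, measurable sets are approximated by cylinders, so multiplication by their characteristic functions preserves integrability.

## 6. The change of variables theorems

For $h:Y\to X$ and a function $\varphi$ on $\mathrm{Gr}(Y)$, we put
$$h_!\varphi(x)=\int_{\mathrm{Gr}(Y_x)}\varphi\,d\mathcal H^f\in\widehat{\mathcal M}_{\kappa(x)}$$
whenever this integral exists. The integer $f$ will be specified in each case.

### 6.1. The case of subimmersions

**6.1.1. Proposition.** *Suppose that $h$ is a subimmersion of rank $s$ on a dense Zariski open set $U\subset Y_K$ of dimension $n=s+f$. Suppose that $\varphi\mathbf L^{-j_h}$ is $\mu_Y$-integrable. Then $h_!\varphi$ is defined at every $s$-heavy arc and is $\mathcal H^s$-integrable, and*
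$$\int h_!\varphi\,d\mathcal H^s=\int\varphi\,\mathbf L^{-j_h}\,d\mu_Y .$$

*Proof.* Let $x=h(y)$ be heavy. Additivity of transcendence degrees gives $w_s(x)+w_f(y/x)\le w_n(y)$. So the $f$-heavy arcs of $Y_x$ are heavy in $Y$, and lie in $\mathrm{Gr}(U)$. Lemma 3.3.3 now gives
$$\deg_f(\varphi|_{Y_x})+w_s(x)\le\deg_n(\varphi\mathbf L^{-j_h}).$$
Hence the assertions are preserved under limits.

By Remark 5.2.4, we may assume that $\varphi$ is elementary on a small cylinder $C$ around a heavy arc. We take $C$ as in Lemma 3.3.2. By Theorem 5.1.1, after intersecting $C$ with the preimage of a cylinder, we may assume that $S=h(C)$ is $s$-stable.

Let $\varphi$ be given by $a\in\mathcal M_{\pi_mC}$, with $m$ large. Choose a level $l\ge m+j$ of $S$, and consider the constructible set
$$I=\{(\pi_my,\pi_lh(y)):y\in C\}\subset\pi_mC\times\pi_lS .$$
By (1), its fibres over $\pi_mC$ have class $\mathbf L^{s(l-m)-j}$. So the pullback $a_I$ of $a$ to $I$ satisfies
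$$|a_I|=|a|\,\mathbf L^{s(l-m)-j}.$$

For $y\in C(F)$, the sets $h(\mathcal B(y,m))\subset S\otimes F$ are both $s$-stable of level $l$. By Lemma 3.2.2, the first contains every point of $S$ congruent to $h(y)$ modulo $t^l$. Consequently, for $x\in S$, the fibre of $I$ at $x$ is $\pi_mC_x$, where $C_x=C\cap\mathrm{Gr}(Y_x)$.

By Lemma 3.3.2, in each ball of radius $|t|^{m'}$ that meets it, with $m'\geq m$, the set $C_x$ is isometric to a coset of $t^{m'}\ker M$. So $C_x$ is $f$-stable of level $m$.

It follows that $h_!\varphi$ is the elementary function on $S$ defined by $\mathbf L^{-fm}a_I$, viewed over $\pi_lS$. Its integral is
$$|a_I|\,\mathbf L^{-fm-sl}=|a|\,\mathbf L^{-nm-j}.\qquad∎$$

### 6.2. The general case

Let $Y$ be flat and reduced of pure dimension $d$, and let $h:Y\to X$ be any morphism of formal schemes.

Apply Proposition 4.3.1 to the irreducible components of finitely many affine open subsets of $Y$. It shows that the sequence $(r_i)$ extends uniquely from the heavy arcs to a locally constant function on $\mathrm{Gr}(Y)^{\rm sm}$. This function takes finitely many values. It is constant if $X$ is affine and $Y$ is affine and integral.

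Let $\mathrm{Gr}(Y)^{\delta,f}$ be the set of smooth arcs at which
$$\sum r_ip^{-i}=\delta,\qquad d-\sum r_i=f .$$
These open sets partition the smooth arcs, which include all heavy arcs. By compactness of the sets $\mathrm{Gr}(Y)_{\geq c}$, they are measurable.

**6.2.1. Theorem.** *Let $\varphi$ be a function on $\mathrm{Gr}(Y)^{\delta,f}$ such that $\varphi\mathbf L^{-J_h}$ is $\mu_Y$-integrable. Then $\varphi$ is $\mathcal H^f$-integrable on the fibre over every $\delta$-heavy arc of $X$. The function $h_!\varphi$ is $\mathcal H^\delta$-integrable, and*
$$\int_{\mathrm{Gr}(X)}\Big(\int_{\mathrm{Gr}(Y_x)}\varphi\,d\mathcal H^f\Big)d\mathcal H^\delta(x)=\int_{\mathrm{Gr}(Y)}\varphi\,\mathbf L^{-J_h}\,d\mu_Y .$$

*Proof.* A smooth arc of an affine open subset lies on exactly one of its irreducible components. By additivity, we may therefore assume that we are in the situation of Proposition 4.3.1. We identify each $\mathrm{Gr}(Y_i)$ with a closed subset of $\mathrm{Gr}(Y)$ containing the smooth arcs.

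We claim that if $\psi\mathbf L^{-j_{c_i}}$ is integrable on $Y_i$, then $\psi\mathbf L^{-j_{c_i'}}$ is integrable on $Y_{i+1}$, and
$$\int\psi\,\mathbf L^{-j_{c_i}}d\mu_{Y_i}=\int\psi\,\mathbf L^{-j_{c_i'}}d\mu_{Y_{i+1}}.\tag{7}$$

By (3) and Remark 5.2.4, we may assume that $\psi$ is elementary on a cylinder in $\mathrm{Gr}(U_i)$ on which both Jacobian orders are constant. Both integrands are then elementary. By Proposition 6.1.1, the two sides of (7) are the integrals of $c_{i!}\psi$ and $c'_{i!}\psi$.

The square (2) identifies the finite fibres of $c_i$ and $c_i'$, together with their residue fields. Hence $c'_{i!}\psi=(c_{i!}\psi)\circ(g\times\mathrm{id})$. The map $g\times\mathrm{id}$ preserves weights. On $\mathrm{Gr}_l$, its fibres are affine spaces of dimension $(n_{i+1}-n_i)l$. So it preserves the integrals of elementary functions on cylinders, and hence all integrals. This proves (7).

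From (5) and (7), the function $\varphi\mathbf L^{-j_{h_e}}$ is integrable on $Y_e$, and
$$\int\varphi\,\mathbf L^{-J_h}d\mu_Y=\int\varphi\,\mathbf L^{-j_{h_e}}d\mu_{Y_e}.$$
By Proposition 6.1.1, the right side equals $\int h_{e!}\varphi\,d\mathcal H^{p^e\delta}$.

The fibre of $h_e$ over $\lambda^ex$ is a closed formal subscheme of $Y_x$. It contains all arcs of $Y_x$ at which $\varphi\neq0$. So $h_{e!}\varphi=(h_!\varphi)\circ g^e$. Finally, by §4.2, the map $g^e$ takes elementary functions for $\mathcal H^{p^e\delta}$ to elementary functions for $\mathcal H^\delta$, preserving integrals and weights. ∎

**6.2.2. Theorem.** *Let $B\subset\mathrm{Gr}(Y)$ be a measurable set on which $h$ is injective. Up to a set of measure zero, $B$ is the disjoint union of the finitely many sets $B_\delta=B\cap\mathrm{Gr}(Y)^{\delta,0}$. For each $\delta$:*

1. *The set $A_\delta=h(B_\delta)$ is $\mathcal H^\delta$-measurable. Its measure is non-zero if and only if $\mu_Y(B_\delta)\ne0$.*
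2. *A function $\psi$ on $A_\delta$ is $\mathcal H^\delta$-integrable if and only if $(\psi\circ h)\mathbf L^{-J_h}$ is $\mu_Y$-integrable on $B_\delta$. In that case*
$$\int_{A_\delta}\psi\,d\mathcal H^\delta=\int_{B_\delta}(\psi\circ h)\,\mathbf L^{-J_h}\,d\mu_Y .$$

*Proof.* For a heavy arc $y\in\mathrm{Gr}(Y)^{\delta,f}$ with image $x$, Proposition 4.3.1 and Lemma 3.3.3 give
$$w_d(y)-J_h(y)=w_\delta(x)+w_f(y/x).\tag{8}$$
If $y\in B$, injectivity gives $\kappa(y)=\kappa(x)$. Then $w_f(y/x)=-\infty$ unless $f=0$. So every heavy arc of $B$ lies in some $B_\delta$, which proves the first assertion.

For the rest, we may assume that we are in the situation of Proposition 4.3.1, with $f=0$ and $B=B_\delta$. Let $\psi$ be any $\mathcal H^\delta$-integrable function on $\mathrm{Gr}(X)$. We show that
$$\Phi=1_B\,(\psi\circ h)\,\mathbf L^{-J_h}$$
is integrable. By (8), $\deg_d\Phi\le\deg_\delta\psi$. So we may assume that $\psi$ is elementary, on a stable set $S$.

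The image set $S\cup h(\mathrm{Gr}(Y_e))$ has dimension at most $\delta$. By Theorem 5.1.1 and Lemma 3.2.2, $S$ is open and closed in it near each heavy arc. Hence every heavy arc of $Y$ lies in a cylinder of smooth arcs on which $J_h$ is constant, and which $h$ maps either into $S$ or into its complement. On such a cylinder, $\Phi$ is $1_B$ times an elementary function, so it is integrable.

Since $j_{h_e}\ge0$, the arcs with $w_d-J_h\ge c$ lie in $\mathrm{Gr}(Y_e)_{\ge c}$. This is a compact set of heavy arcs, so finitely many of these cylinders cover it. Outside them, $\deg_d\Phi$ is at most $c$ plus a constant depending only on $\psi$. Letting $c\to-\infty$ shows that $\Phi$ is integrable.

Conversely, suppose that $\psi$ is a function for which $\Phi$ is integrable. Apply Theorem 6.2.1 to $\varphi=1_B(\psi\circ h)$. The fibre of $B$ over $x\in A_\delta$ is a single $\kappa(x)$-rational arc, so $h_!\varphi=1_{A_\delta}\psi$. This proves 2.

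Taking for $\psi$ the characteristic function of the image set $h(\mathrm{Gr}(Y_e))$ shows that $A_\delta$ is measurable. If $B$ contains a heavy arc, then so does $A_\delta$, by (8), and its measure is non-zero by Proposition 5.2.3. Otherwise the formula gives $\mathcal H^\delta(A_\delta)=0$. ∎

**6.2.3. Remark.** Suppose that $X$ is also flat and reduced of pure dimension $d$. We have $\delta=d$ exactly when $r_0=d$, and then $J_h=\operatorname{ord}\mathrm{Jac}_h$ at heavy arcs. The other smooth arcs have infinite Jacobian order. Their images, like those of the non-smooth arcs, lie in an image set of dimension less than $d$. So the case $\delta=d$ of Theorem 6.2.2, with $\psi=\mathbf L^{-\alpha}$, is the formula of [S], read in $\widehat{\mathcal M}_k$. The cases $\delta<d$ describe the wild locus.

### 6.3. The examples

Here $R=k[[t]]$ has characteristic $p$, and all computations are made at heavy arcs.

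**6.3.1. Example.** Let $h(a,b,c)=(a^{p^2},c,a^pc+b^p)$ on $\mathbb B^3$. Then $dh(\alpha,\beta,\gamma)=(0,\gamma,a^p\gamma)$, so $r_0=1$ and $j_h=0$. Next,
$$\Gamma_1=\big\{\big((\alpha,\beta,0),\ (0,\gamma,a^p\gamma+\alpha^pc+\beta^p)\big):\alpha,\beta,\gamma\in L\big\}.$$
Since $c\notin L^p$, we have $T_2=0$. Hence $r_1=2$ and $\delta=1+2/p$.

The integer $J_h$ is the colength of $R_F^pc+R_F^p$ in $R_F\cap(L^pc+L^p)$. Writing $c=\sum_{i<p}t^ic_i^p$, we find
$$J_h=\min_{i\ge1}\operatorname{ord}c_i=\lfloor\operatorname{ord}(c')/p\rfloor .$$
The set $\{J_h\ge m\}$ has measure $\mathbf L^{-(p-1)m}$. Therefore
$$\mathcal H^{1+2/p}\big(h(\mathrm{Gr}(\mathbb B^3))\big)=\sum_{m\ge0}(1-\mathbf L^{1-p})\mathbf L^{-pm}=\frac{\mathbf L^p-\mathbf L}{\mathbf L^p-1}.$$

**6.3.2. Example.** Let $h(u,y)=(u,\sum_{i<p}u^iy_i^p)$ on $\mathbb B^{p+1}$. It is injective on $\{u'\ne0\}$. In the same way, $r_0=1$, $r_1=p$, and $J_h$ is the colength of $\sum u^iR_F^p$ in $R_F$. Comparing Wronskians, the determinant of $(u^i)$ in the $R_F^p$-basis $(t^i)$ is $(u')^{p(p-1)/2}$. So $J_h=\frac{p-1}{2}\operatorname{ord}(u')$.

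**6.3.3. Remark.** *Universal homeomorphisms must be trivialized.* Let $Z\subset\mathbf A_k^m$ be closed, let $\phi$ be a polynomial, and put $Z'=\{(y,z):z\in Z,\ y^p=\phi(z)\}$. Take $h(y,z)=(y^p,z)$ and $B=\pi_1^{-1}(Z')$. Then $J_h=0$ and $\delta=m+1/p$.

In the ordinary Grothendieck ring, with $\mathbf L$ inverted, one has
$$\mu(B)=[Z']\mathbf L^{-m-1},\qquad [\pi_nh(B)]\mathbf L^{-\delta n}=[Z]\mathbf L^{-m-1}\quad(p\mid n).$$
So the formula forces $[Z']=[Z]$. By noetherian induction, these relations identify all universally homeomorphic varieties. Assuming a weak form of resolution of singularities, they do not all hold in the ordinary Grothendieck ring [AnSS].

**6.3.4. Remark.** *The non-smooth arcs must be treated separately.* Let $Y=\{a^p=b^pc\}\subset\mathbb B^3$ and $h=(c,a^{p^2},b^{p^2})$. This map is injective on arcs. On the smooth locus, $u=a/b$ and $b$ are coordinates, and $h=(u^p,(ub)^{p^2},b^{p^2})$. So $\delta=1/p+1/p^2<1$.

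The arcs with $a=b=0$ have measure zero in $Y$, but their image has dimension $1$. Such arcs are handled by applying the theorems to each of the finitely many subschemes described at the end of §4.3.

## References

[A] S. Anscombe, *On Lambda functions in henselian and separably tame valued fields*, arXiv:2505.07518.

[AnSS] T. Annala, M. Satriano, E. Sundbo, *Grothendieck ring of varieties and at-the-characteristic numerical invariants*, arXiv:2610.02690.

[BKL] P. Bürgisser, A. Kulkarni, A. Lerario, *Nonarchimedean integral geometry*, arXiv:2206.03708.

[CL] R. Cluckers, F. Loeser, *Motivic integration in all residue field characteristics for Henselian discretely valued fields of characteristic zero*, arXiv:1102.3832.

[CNS] A. Chambert-Loir, J. Nicaise, J. Sebag, *Motivic integration*, Progr. Math. 325, Birkhäuser, 2018.

[D] A. Ducros, *Variation de la dimension relative en géométrie analytique p-adique*, Compos. Math. 143 (2007).

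[dFD] T. de Fernex, R. Docampo, *Differentials on the arc space*, Duke Math. J. 169 (2020).

[dFM] T. de Fernex, Z. Mere, *Relative Mather discrepancy on arc spaces*, arXiv:2508.12420.

[DL] J. Denef, F. Loeser, *Germs of arcs on singular algebraic varieties and motivic integration*, Invent. Math. 135 (1999).

[F] H. Federer, *Geometric measure theory*, Springer, 1969.

[NS] J. Nicaise, J. Sebag, *A note on motivic integration in mixed characteristic*, arXiv:0912.4887.

[Re] A. Reguera, *Towards the singular locus of the space of arcs*, Amer. J. Math. 131 (2009).

[S] J. Sebag, *Intégration motivique sur les schémas formels*, Bull. Soc. Math. France 132 (2004).

[SU] M. Satriano, J. Usatine, *Motivic integration for singular Artin stacks*, arXiv:2309.11442.

[vR] A. C. M. van Rooij, *Non-Archimedean functional analysis*, Marcel Dekker, 1978.

[Y] T. Yasuda, *Motivic integration over wild Deligne–Mumford stacks*, arXiv:1908.02932.
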